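\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\Fl}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\back}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sh}{\operatorname{Sh}}
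\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\aug}{\operatorname{aug}}

\begin{document}

\title[A torsion Jacquet--Langlands correspondence for $\SO(p,q)$]
{Special cycles and a torsion Jacquet--Langlands correspondence between
$\SO(p,q)$ and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arithmetic quotients $X$ of the symmetric space of $\SO(p,q)$ carry special
cycles which behave like algebraic cycles, although $X$ is in general not
Hermitian. Suppose that $q$ is even and that $X$ comes from a quadratic form
over a totally real field of degree at least $q/2$. We show that in all degrees
below $p$ the cohomology of a flag bundle over $X$, with arbitrary finite
coefficients, is Hecke-equivariantly isomorphic to that of an orthogonal
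Shimura variety. The isomorphism takes the span of the special cycles onto the
span of the algebraic special cycles. The range of degrees is sharp for even
$p$.

As an application, we extend the vanishing of generic mod $\ell$ cohomology
from Shimura varieties to $X$ in these degrees.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about torsion in the cohomology of an arithmetic group
rests on algebraic geometry. It therefore applies to Shimura varieties and to
the locally symmetric spaces in their boundaries. The spaces attached to
$\SO(p,q)$ with $p,q\geq 4$ are of neither kind. Nevertheless, the Weil
representation shows that their rational cohomology in low degrees closely
resembles that of a variety. In this paper we find, for a large family of
these spaces, a variety which accounts for the resemblance integrally.

\medskip

Let $F$ be a totally real field of degree $d$. Let $V$ be a quadratic space
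over $F$ of dimension $m=p+q$, of signature $(p,q)$ at one real place $\tau_1$
and positive definite at the others. Put $G=\Orth(V)$, and let $D$ be the space
of negative $q$-planes $N\subset V_{\tau_1}$. For a small compact open subgroup
$K\subset G(\A_f)$ (see Section~\ref{notation}) we have the manifold
\[
X_K=G(F)\back D\times G(\A_f)/K .
\]
A totally positive subspace of $V$ of dimension $t$ defines a special cycle of
codimension $tq$ in $X_K$. Kudla and Millson \cite{KM} proved that the classes
of these cycles are the Fourier coefficients of a Siegel modular form of weight
$m/2$. Funke and Millson extended this to local coefficients \cite{FM1} and,
for $F=\Q$, determined the behavior of the classes at the Borel--Serre boundary
\cite{FM2}. Bergeron, Millson and Moeglin \cite{BMM} proved Hodge type
theorems, according to which theta lifts account for the cuspidal cohomology in
low degrees.

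The modular forms in these results depend on $V$ only through its finite adelic
completion $V_f$. The degree $tq$ depends only on the total number of negative
squares, and not on the real places where they sit. This suggests moving the
negative squares from one real place to another.

\medskip

Assume that $q=2r$ with $2\leq r\leq d$, and choose distinct real places
$\tau_1,\dots,\tau_r$. There is a quadratic space $V'$ with $V'_f\simeq V_f$
which has signature $(m-2,2)$ at these $r$ places and is positive definite at
the others. We identify $V'_f$ with $V_f$. Then $V'$ defines a Shimura variety
$\Sh_K$ of dimension $r(m-2)$, with the same Hecke algebra as $X_K$. Its special
cycles are algebraic, of complex codimension $tr$. On the side of $V$, we let
\[
\pi\colon Z_K\longrightarrow X_K
\]
be the bundle of orthogonal decompositions $N=z_1\oplus\dots\oplus z_r$ into
oriented planes. Our main result is the following.

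\begin{theorem}\label{main}
For every $i<p$, every small $K$ and every finite $K$-module $E$, there is an
isomorphism
\[
\Psi\colon H^i(Z_K,E)\xrightarrow{\ \sim\ } H^i(\Sh_K,E).
\]
These isomorphisms have the following properties.
\begin{enumerate}
\item They commute with homomorphisms of coefficients, with cup products, and
with all Hecke operators, including those at the ramified primes.
\item A class is supported on a special cycle of $Z_K$ if and only if its image
is supported on the corresponding special cycle of $\Sh_K$. In particular, if
$tq<p$, then $\Psi$ maps the group generated by the special cycles of
codimension $tq$ with coefficients in $E$ onto the group generated by the
algebraic special cycles of codimension $tr$ with coefficients in $E$.
\item If $E$ has odd order, then $\Psi\circ\pi^*$ embeds $H^i(X_K,E)$ as a
Hecke-equivariant direct summand of $H^i(\Sh_K,E)$.
\end{enumerate}
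\end{theorem}

Passing to the limit, we obtain the same isomorphism with coefficients in
$\Z_\ell$, for every prime $\ell$. So for $i<p$ the torsion subgroups of
$H^i(Z_K,\Z)$ and $H^i(\Sh_K,\Z)$ are isomorphic as Hecke modules. For $q=4$ the
hypothesis on $F$ only says that $X_K$ is compact. The bound $i<p$ cannot be
improved when $p$ is even, see Remark~\ref{sharp}.

We deduce Theorem~\ref{main} from Theorem~\ref{move}, which moves one negative
plane between any two real places. That theorem holds for all signatures, and
for compact and non-compact quotients alike.

\medskip

{\it Vanishing of generic cohomology}.
By Theorem~\ref{main}(3), a restriction on the mod $\ell$ Hecke eigenvalues of
$\Sh_K$ is also a restriction for $X_K$. We apply this to the vanishing theorem
of Caraiani and Scholze \cite{CS}, in the form proved for abelian type by Yang
and Zhu \cite{YZ}. Put $H=\Res_{F/\Q}\SO(V)$.

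\begin{theorem}\label{vanishing}
Keep the assumptions of Theorem~\ref{main}. Let $v$ be an odd prime such that
$K=K_vK^v$ with $K_v$ hyperspecial in $H(\Q_v)$, and let $\ell\geq m$ be a prime
different from $v$. If $\mathfrak m$ is a generic maximal ideal of
$\Fl[K_v\back H(\Q_v)/K_v]$, then
\[
H^i(X_K,\Fl)_{\mathfrak m}=0\qquad\text{for all } i<p .
\]
\end{theorem}

Genericity is recalled in Section~\ref{applications}. For $p>q$ the real rank
is $q$, and the first special cycles occur in degree $q$. So for large $p$ both
theorems reach far beyond the rank, into degrees where the cohomology is not
spanned by invariant forms \cite{MR}.

\medskip

{\it Relation to other work}.
With complex coefficients, one can compare Hecke eigenvalues on $X_K$ and
$\Sh_K$ through Arthur's classification and theta lifting, as in \cite{BMM}.
This gives no information on torsion, and we use neither tool. Calegari and
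Venkatesh \cite{CV} introduced the idea of a Jacquet--Langlands correspondence
for torsion, and compared orders of torsion groups for hyperbolic $3$-manifolds.
Scholze \cite{Sch} transfers torsion classes to a Shimura variety through its
boundary. Treumann and Venkatesh \cite{TV} transfer mod $\ell$ classes from the
fixed points of an automorphism of order $\ell$. For a geometric correspondence
between two Shimura varieties, see \cite{HS}. We know of no earlier comparison
of the kind in Theorem~\ref{main}.

We were guided by the analogy between real places and the legs of a shtuka,
which underlies the plectic conjectures of Nekov\'a\v r and Scholl \cite{NS}.
In that language $\Sh_K$ has $r$ distinct legs, and $Z_K$ is what one gets when
they collide, as in the fusion of \cite{La}.

\medskip

{\it The method}.
Let $U\subset V$ be a rational subspace which has signature $(k,2)$ at $\tau_1$
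and is positive definite elsewhere. It gives a locus in $Z_K$ which is, up to a
finite cover, the product of the Shimura variety of $U$ and a manifold attached
to $U^\perp$. We apply an automorphism of $\C$ to the first factor only. By the
conjugation theorem of Langlands, Milne and Shih, the result is a locus of the
same kind for a quadratic space in which one negative plane has changed places.

In Section~\ref{conjugation} we make these conjugations compatible with all
inclusions among the loci. The device there is to add a positive definite
space, which is familiar from \cite{YZZ,Ku2}. In Section~\ref{local} we show
that the diagram of all the loci has the same cohomology as $Z_K$ in degrees
below $p$, even locally on $Z_K$. This is a quantitative form of the general
position arguments used in homological stability. In Section~\ref{global} we
combine the two.

The method has limits. It gives no transfer for $F=\Q$, where there is no second
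real place. If $q$ is odd or $q>2d$, it changes the signature but does not reach
a Shimura variety. It says nothing about the middle degree of $X_K$.

\section{Notation and conventions}\label{notation}

\subsection{Quadratic spaces}
Quadratic spaces are non-degenerate, and $\A_f$ is the ring of finite adeles of
$F$. For a quadratic space $V$ over $F$ we put $V_f=V\otimes_F\A_f$. For a real
embedding $\sigma$ we put $V_\sigma=V\otimes_{F,\sigma}\R$, and we let
$q_\sigma(V)$ be its negative index. By the Hasse--Minkowski theorem, $V$ is
determined by $V_f$ and the $q_\sigma(V)$.

A space $U$ is \emph{of type} $\tau$ if $q_\tau(U)=2$ and $q_\sigma(U)=0$ for
$\sigma\neq\tau$. We then let $\Omega(U)$ be the complex manifold of oriented
negative planes in $U_\tau$. It has two contractible components. The reversal
of orientation $z\mapsto\bar z$ exchanges them and is antiholomorphic.

\subsection{Flag bundles}
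Let $V$ have arbitrary signatures and put $G=\Orth(V)$. Let
$I=(\sigma_1,\dots,\sigma_k)$ be a list of real places in which each $\sigma$
occurs at most $q_\sigma(V)/2$ times. We let $D_I(V)$ be the manifold of tuples
$y=(N,z_1,\dots,z_k)$ such that
\begin{itemize}
\item $N=(N_\sigma)_\sigma$, with $N_\sigma\subset V_\sigma$ a maximal negative
definite subspace;
\item $z_j\subset N_{\sigma_j}$ is an oriented plane, and planes at the same
place are orthogonal.
\end{itemize}
We write $N=N(y)$ and define
\begin{equation}
Z_I(V)_K=G(F)\back D_I(V)\times G(\A_f)/K .
\end{equation}
The order of the list is immaterial. The spaces of the introduction are
\[
X_K=Z_\emptyset(V)_K,\qquad Z_K=Z_{(\tau_1,\dots,\tau_1)}(V)_K,\qquad
\Sh_K=Z_{(\tau_1,\dots,\tau_r)}(V')_K .
\]

We call a compact open subgroup $K$ \emph{small} if, for some odd prime
$\lambda$, it preserves a lattice $\Lambda\subset V\otimes_\Q\Q_\lambda$ and acts
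trivially on $\Lambda/\lambda\Lambda$. Then $K$ is neat, and $G(F)$ acts freely
and properly discontinuously on $D_I(V)\times G(\A_f)/K$.

A finite $K$-module $E$, always with continuous action, defines a local system
on $Z_I(V)_K$. If $g^{-1}K_1g\subset K$, right translation by $g$ is a finite
covering $Z_I(V)_{K_1}\to Z_I(V)_K$. We say that a family of maps \emph{commutes
with Hecke operators} if it commutes with pullback and transfer along all these
coverings.

\subsection{Special cycles}\label{cycles}
Let $\xi\in V_f^t$ be a tuple whose Gram matrix $(\xi,\xi)$ has entries in $F$
and is totally positive definite. We set
\begin{equation}
C(\xi)=\{[y,g]\in Z_I(V)_K;\ x\perp N(y)\text{ for some }x\in V^t\cap gK\xi\}.
\end{equation}
This is the image of a properly immersed submanifold of codimension $tq$, where
$q=\sum_\sigma q_\sigma(V)$. It is pulled back from $Z_\emptyset(V)_K$. The same
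$\xi$ defines a cycle $C'(\xi)$ for every $V'$ with $V'_f=V_f$. On a Shimura
variety these are the algebraic cycles of \cite{Ku1,Ku2}.

A class is \emph{supported on} $C(\xi)$ if it vanishes on the complement.
Suppose $q\geq2$. Then two local branches of $C(\xi)$ meet in codimension at
least $2$ in each. Hence the classes of degree $tq$ supported on $C(\xi)$ are
exactly the sums of duals of its immersed components, each equipped with a
parallel section of $E$ twisted by the normal orientation. Following \cite{FM1},
we call these \emph{special cycles with coefficients in} $E$.

\subsection{The distinguished plane}\label{standing}
In Sections~\ref{local} and~\ref{global} we fix a space $V$ of dimension $m$ and
a list $I=(\tau,J)$. We write $z$ for the first plane, and put
\begin{equation}
s_\tau=q_\tau(V)-2,\qquad s_\sigma=q_\sigma(V)\ \ (\sigma\neq\tau),\qquad
n=m-2-\max_\sigma s_\sigma .
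\end{equation}
We assume $n\geq1$. Let $\calW$ be a small skeleton of the following category.
Its objects are the quadratic spaces $W$ with $\dim W\leq m-2$ and
$q_\sigma(W)=s_\sigma$ for all $\sigma$. Its morphisms are the isometric
embeddings. Note that $\calW$ depends only on $m$ and the $s_\sigma$.

The orthogonal complement of a morphism $W_0\to W_1$ is totally positive.
Therefore $D_J$ is a covariant functor on $\calW$. The orthogonal complement $U$
of an embedding $W\to V$ is of type $\tau$, and adjoining $z$ to $N_\tau$ gives
an embedding
\begin{equation}\label{product}
\Omega(U)\times D_J(W)\hookrightarrow D_I(V).
\end{equation}

\section{Conjugation of orthogonal Shimura varieties}\label{conjugation}

\subsection{The varieties $M_\tau(\bU)$}
Let $\bU$ be a quadratic space over $\A_f$. We let $M_\tau(\bU)$ be the set of
isomorphism classes of triples $y=(U,z,\eta)$, where $U$ is of type $\tau$,
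$z\in\Omega(U)$, and $\eta\colon\bU\to U_f$ is an isometry. If this set is not
empty, then
\begin{equation}\label{uniform}
M_\tau(\bU)=\Orth(U)(F)\back\Omega(U)\times\Isom(\bU,U_f),
\end{equation}
and the action is free and properly discontinuous. For small
$K\subset\Orth(\bU)$, the quotient $M_\tau(\bU)/K$ is a smooth quasi-projective
variety \cite{BB}. The space \eqref{uniform} is the inverse limit of these
varieties.

A totally positive space $Q$ gives a map
\[
M_\tau(\bU)\to M_\tau(\bU\oplus Q_f),\qquad
y\mapsto y\oplus Q=(U\oplus Q,z,\eta\oplus1).
\]
It is algebraic at finite level \cite{Bo}. It is injective, since an isomorphism
$y\oplus Q\simeq y_1\oplus Q$ is the identity on $Q$. We record the special
cycles through $y$ by the set
\[
L(y)=\eta^{-1}\{u\in U;\ u\perp z\}\subset\bU .
\]

Fix $\alpha\in\Aut(\C)$ and put $\tau'=\alpha\circ\tau$. We call a bijection
$M_\tau(\bU)\to M_{\tau'}(\bU)$ \emph{$\alpha$-linear} if it is induced on points
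by isomorphisms of varieties
$\alpha(M_\tau(\bU)/K)\simeq M_{\tau'}(\bU)/K$, for all small $K$.

\begin{proposition}\label{conj}
There are $\alpha$-linear bijections $c\colon M_\tau(\bU)\to M_{\tau'}(\bU)$, for
all $\bU$, such that
\begin{itemize}
\item[(a)] $c$ commutes with all isometries $\bU\simeq\bU_1$;
\item[(b)] $c(y\oplus Q)=c(y)\oplus Q$ for every totally positive $Q$;
\item[(c)] $L(c(y))=L(y)$.
\end{itemize}
\end{proposition}

The proof occupies the rest of this section.

\subsection{Conjugation from a base point}
We use Langlands' conjecture on conjugates of Shimura varieties. It was proved
by Milne and Shih \cite{MS} for abelian type, and by Borovoi and Milne in
general. We need the following case of \cite[II.4.1, II.4.2]{Mi}.

\begin{theorem}\label{langlands}
Let $(H,\calX)$ be a Shimura datum. Let $h\in\calX$ factor through a $\Q$-torus
$T\subset H$ with $T(\R)$ compact, and let $\mu$ be its cocharacter. There is a
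$T$-torsor over $\Q$ with a finite adelic point, depending only on
$(T,\mu,\alpha)$, with the following property.

Let $H^\alpha\supset T$ be the inner twist of $H$ by this torsor, and let
$g\mapsto g^\alpha$ be the resulting isomorphism of finite adelic groups. Let
$h^\alpha$ be the homomorphism into $T_\R$ with cocharacter $\alpha\mu$, and let
$\calX^\alpha$ be its $H^\alpha(\R)$-conjugacy class. Then
$(H^\alpha,\calX^\alpha)$ is a Shimura datum, and there is an isomorphism
\[
\alpha\Sh(H,\calX)\simeq\Sh(H^\alpha,\calX^\alpha)
\]
which is equivariant for $g\mapsto g^\alpha$ and sends $\alpha[h,1]$ to
$[h^\alpha,1]$.
\end{theorem}

A \emph{base point} is a pair $b=(U_0,z_0)$, where $U_0$ is a plane of type
$\tau$ and $z_0\in\Omega(U_0)$. We apply the theorem to
$T=\Res_{F/\Q}\SO(U_0)$ and the homomorphism $h$ which rotates $z_0$. Twisting
$U_0$ by the torsor gives a quadratic plane $U_0'$ and a $T$-equivariant isometry
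$a\colon U_{0,f}\to U'_{0,f}$.

For $P\neq0$ totally positive, the twist of $\SO(U_0\oplus P)$ is
$\SO(U'_0\oplus P)$, and $g\mapsto g^\alpha$ is conjugation by $a\oplus1$. The
cocharacter $\alpha\mu$ is non-trivial only at $\tau'$. Since we have a Shimura
datum, $\SO(U_0'\oplus P)$ is non-compact exactly at $\tau'$. The plane $U_0'$ is
definite at every place because $T(\R)$ is compact. So $U_0'$ is of type $\tau'$,
and $h^\alpha$ corresponds to a point $z_0'\in\Omega(U'_0)$.

We say that $b$ is \emph{available} for $\bU$ if $\bU\simeq(U_0\oplus P)_f$ with
$P$ totally positive, possibly zero.

\begin{lemma}\label{base}
If $b$ is available for $\bU$, there is a unique $\alpha$-linear bijection
$c_b\colon M_\tau(\bU)\to M_{\tau'}(\bU)$ such that
\begin{equation}\label{formula}
c_b(U_0\oplus P,z_0,\eta)=(U_0'\oplus P,z_0',(a\oplus1)\eta)
\qquad\text{for all }\eta .
\end{equation}
The maps $c_b$ satisfy {\rm(a)} and {\rm(b)}.
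\end{lemma}

\begin{proof}
Put $U=U_0\oplus P$. The points on the left of \eqref{formula} are dense at every
finite level, since $\SO(U)(F)$ is dense in $\SO(U_\tau)$. This gives uniqueness.
It also reduces (a) and (b) to these points, where they are clear.

If $P=0$, then $M_\tau(\bU)=T(\Q)\back\Isom(\bU,U_{0,f})$, and \eqref{formula}
defines $c_b$. Suppose $P\neq0$, and put
\[
\widetilde M=\SO(U)(F)\back\Omega(U)\times\Isom(\bU,U_f).
\]
This is the contracted product over $\SO(U_f)$ of the Shimura variety of
$\SO(U)$ with $\Isom(\bU,U_f)$. Theorem~\ref{langlands} and the map
$\eta\mapsto(a\oplus1)\eta$ therefore give an $\alpha$-linear bijection from
$\widetilde M$ to its analogue for $U'_0\oplus P$, and it satisfies
\eqref{formula}.

Choose a reflection $\rho\in\Orth(P)(F)$. Then $M_\tau(\bU)$ is the quotient of
$\widetilde M$ by the algebraic involution $(z,\eta)\mapsto(\rho z,\rho\eta)$, and
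likewise for $\tau'$. Now $\rho$ fixes $z_0$ and $z_0'$ and commutes with
$a\oplus1$. So our bijection commutes with the involutions on a dense set, hence
everywhere, and it descends.
\end{proof}

\subsection{Independence of the base point}

\begin{lemma}\label{labels}
We have $L(c_b(y))=L(y)$.
\end{lemma}

\begin{proof}
Write $y=(U,z,\eta)$ and $c_b(y)=(U_1,z_1,\eta_1)$. Let $u\in U$ be non-zero and
orthogonal to $z$. Then $(u,u)$ is totally positive. Let $Q=Fe$ with
$(e,e)=(u,u)$. The reflection $\rho$ of $U\oplus Q$ in $u-e$ fixes $z$ and sends
$e$ to $u$. So
\[
g=(\eta\oplus1)^{-1}\rho\,(\eta\oplus1)\in\Orth(\bU\oplus Q_f)
\]
fixes $y\oplus Q$. By (a) and (b) it fixes $c_b(y)\oplus Q$. This means that
$\gamma=(\eta_1\oplus1)g(\eta_1\oplus1)^{-1}$ is a rational isometry of
$U_1\oplus Q$ which fixes $z_1$. Hence $\gamma e=\eta_1\eta^{-1}u$ is rational and
orthogonal to $z_1$. This proves $L(y)\subset L(c_b(y))$. The same argument
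applies to $c_b^{-1}$.
\end{proof}

\begin{lemma}\label{rigid}
If $b$ and $b_1$ are both available for $\bU$, then $c_b=c_{b_1}$.
\end{lemma}

\begin{proof}
By (b) and the injectivity of $y\mapsto y\oplus Q$, we may assume
$\dim\bU\geq3$. The map $\beta=c_{b_1}^{-1}c_b$ is an automorphism of the tower of
varieties $M_\tau(\bU)/K$, and it preserves $L$.

Fix $\eta$ and a component $\Omega^+$ of $\Omega(U)$. As $\Omega^+$ is simply
connected, we can lift $\beta$ through the covering \eqref{uniform}. Thus
\[
\beta(U,z,\eta)=(U,\phi(z),\eta_1)\qquad(z\in\Omega^+),
\]
where $\phi\colon\Omega^+\to\Omega(U)$ is holomorphic and $\eta_1$ is constant.

A totally positive vector $u\in U$ is orthogonal to some $z\in\Omega^+$. So
$\eta_1\eta^{-1}u$ is rational. Such vectors span $U$, hence
$\eta_1\eta^{-1}\in\Orth(U)(F)$. Changing the lift, we may assume
$\eta_1=\eta$. Then $u\perp z$ implies $u\perp\phi(z)$, for all $u\in U$. So
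$\phi(z)\in\{z,\bar z\}$ whenever the plane $z$ is rational. These planes are
dense, and $\phi(\Omega^+)$ lies in one component. Thus $\phi$ is the identity or
$z\mapsto\bar z$. The second map is not holomorphic, so $\beta$ is the identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conj}]
A space of type $\tau$ contains a rational plane of type $\tau$. So if
$M_\tau(\bU)$ is not empty, then some $b$ is available, and we put $c=c_b$. This
is well defined by Lemma~\ref{rigid}. It satisfies (a)--(c) by
Lemmas~\ref{base} and~\ref{labels}. If $M_\tau(\bU)$ is empty, then so is
$M_{\tau'}(\bU)$, by Lemma~\ref{base} for $\alpha^{-1}$.
\end{proof}

\section{The local comparison}\label{local}

We use the notation of \ref{standing}. Define a simplicial manifold by
\begin{equation}
\widetilde\calB_j=\coprod_{W_0\to\dots\to W_j\to V}
\Omega(W_j^\perp)\times D_J(W_0).
\end{equation}
The union is over all chains in $\calW$ followed by an isometric embedding in
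$V$. The face maps omit one $W_i$, and the degeneracies repeat one. The maps
\eqref{product} give an augmentation $f\colon\widetilde\calB_\bullet\to D_I(V)$.

For an abelian group $A$, the sheaf $R^if_*A$ is associated to the presheaf
$O\mapsto H^i(f^{-1}(O)_\bullet,A)$, see \cite[\S5]{De1}. We will prove

\begin{theorem}\label{acyclic}
We have $f_*A=A$, and $R^if_*A=0$ for $0<i<n$.
\end{theorem}

\subsection{Subspaces of small slope}
The quadratic form plays no role in this subsection. For each $\sigma$, fix a
Euclidean norm on $V_\sigma$ and a decomposition
$V_\sigma=R^0_\sigma\oplus N^0_\sigma$ with $\dim R^0_\sigma\geq n+2$. Let
$\pi_\sigma$ be the projection to $R^0_\sigma$. Fix open balls
$B_1,B_2\subset R^0_\tau$.

The \emph{slope} of an $F$-subspace $U\subset V$ is
\[
\slope(U)=\max_\sigma\ \sup_{0\neq u\in U_\sigma}
\frac{|u-\pi_\sigma u|}{|\pi_\sigma u|}\ \in[0,\infty],
\]
with $\slope(0)=0$. We let $\calP(\eps)$ be the poset of those $U$ for which
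$\slope(U)<\eps$ and $\pi_\tau(U_\tau)$ meets both $B_1$ and $B_2$.

\begin{lemma}\label{cone}
For every $\nu$ there is $\kappa\geq1$ with the following property. Let
$\eps>0$ and $k\in\{1,2\}$. Let $U_1,\dots,U_\nu$ be subspaces of dimension at
most $n+1$ and slope less than $\eps$. Then there is $x\in V$ with
$\pi_\tau x\in B_k$ and $\slope(U_i+Fx)<\kappa\eps$ for all $i$.
\end{lemma}

\begin{proof}
Consider the ball $B_k$ in $R^0_\tau$, and the unit ball in $R^0_\sigma$ for
$\sigma\neq\tau$. Let $\rho$ bound the norm on these balls. Each
$\pi_\sigma(U_{i,\sigma})$ is a proper subspace of $R^0_\sigma$. By comparing
volumes, each ball contains a point at distance greater than $\delta$ from these
$\nu$ subspaces, where $\delta>0$ depends only on $\nu$ and the balls.

Now $V$ is dense in $\prod_\sigma V_\sigma$. So we can find $x\in V$ such that,
for every $\sigma$, the vector $\pi_\sigma x$ is such a point and
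$|x-\pi_\sigma x|<\eps$. Let $w=u+\theta x$ with $u\in U_{i,\sigma}$ and
$\theta\in\R$. Then $|\theta|\leq|\pi_\sigma w|/\delta$, and hence
$|\pi_\sigma u|\leq(1+\rho/\delta)|\pi_\sigma w|$. We obtain
\[
|w-\pi_\sigma w|\leq\eps|\pi_\sigma u|+\eps|\theta|
\leq\eps\Bigl(1+\frac{\rho+1}{\delta}\Bigr)|\pi_\sigma w| .
\]
So $\kappa=2+(\rho+1)/\delta$ has the required property.
\end{proof}

The constant grows with $\nu$, so we cannot cone off an arbitrary cycle at once.
We cone off one generator at a time instead.

\begin{lemma}\label{contract}
The posets $\calP(\eps)$ are non-empty. There is $\kappa\geq1$ such that for all
$\eps>0$ and all $i<n$, the restriction map on reduced cohomology
\[
\widetilde H^i(\calP(\kappa\eps),A)\longrightarrow\widetilde H^i(\calP(\eps),A)
\]
is zero.
\end{lemma}

\begin{proof}
For $k=1,2$, let $\calC^{(k)}$ be the augmented chain complex whose generators in
degree $j$ are all tuples $(x_0,\dots,x_j)$ of vectors of $V$ with
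$\pi_\tau x_i\in B_k$. A generator of degree $i$ of
$\calC^{(1)}\otimes\calC^{(2)}$ has $i+2$ entries. Let $\calC(\eps)$ be the
subcomplex spanned by the generators whose entries span a subspace of slope less
than $\eps$. This span then lies in $\calP(\eps)$. Two applications of
Lemma~\ref{cone}, starting from the zero subspace and a smaller $\eps$, show that
$\calC(\eps)$ has a generator of degree $0$. So $\calP(\eps)$ is non-empty.

For $U\in\calP(\eps)$, let $\calC(U)$ be spanned by the generators with entries
in $U$. It is the tensor product of the complexes of all tuples in two non-empty
sets, so it resolves $\Z$. In each degree, the functor $U\mapsto\calC(U)$ is a
direct sum of free functors, one for each generator, based at its span. So it is
a projective resolution of the constant functor. Hence the cohomology of
$\calP(\eps)$ is computed by $\operatorname{Hom}(\calC(\eps),A)$, compatibly with
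change of $\eps$.

Let $u\in\calC(\eps)$ be a cycle of degree $i<n$, of augmentation zero if $i=0$,
which involves at most $\nu$ generators. We claim that $u$ bounds a chain in
$\calC(\kappa_\nu^2\eps)$ which involves at most $2\nu$ generators. Here
$\kappa_\nu$ is the constant of Lemma~\ref{cone}.

The generators in $u$ span subspaces of dimension at most $n+1$. Choose $x$ for
these subspaces by Lemma~\ref{cone}, with $k=1$. Let $x*$ be the operation of
prefixing $x$ to the first tuple. Then
\[
u=\partial(x*u)+(x)\otimes u',\qquad u'=(\aug\otimes1)u,
\]
and $u'$ is a reduced cycle in $\calC^{(2)}$. The generators in $(x)\otimes u'$
have $i+2$ entries and lie in $\calC(\kappa_\nu\eps)$. Choose $x'$ for their
spans, with $k=2$. Then $(x)\otimes u'=\partial\bigl((x)\otimes(x'*u')\bigr)$.
This proves the claim.

We now construct, in degrees $-1\leq i<n$ of the augmented complex $\calC(\eps)$,
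a map $h$ with $\partial h+h\partial=1$. Let $h(1)$ be a generator of degree $0$.
Suppose that $h$ is defined in degrees less than $i$. Suppose also that it sends
each generator to a chain in $\calC(\kappa'\eps)$ which involves at most $\nu'$
generators, with $\kappa'$ and $\nu'$ independent of $\eps$. For a generator $g$
of degree $i$, the cycle $g-h\partial g$ involves at most $1+(i+2)\nu'$
generators. We let $h(g)$ be the chain given by the claim. The new bounds are
again independent of $g$ and $\eps$. After $n$ steps we have a null-homotopy of
the inclusion $\calC(\eps)\subset\calC(\kappa\eps)$ in degrees less than $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{acyclic}}
For a point of $D_I(V)$, put $R_\tau=N_\tau^\perp\oplus z$ and
$R_\sigma=N_\sigma^\perp$ for $\sigma\neq\tau$. Then
$\dim R_\sigma=m-s_\sigma\geq n+2$. For a chain $W_0\to\dots\to W_j\to V$, put
$U=W_j^\perp$ and $\widetilde U=W_0^\perp$. The corresponding piece of
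$\widetilde\calB_j$ is the subset of $D_I(V)$ defined by
\begin{equation}\label{incidence}
z\subset U_\tau\qquad\text{and}\qquad
\widetilde U_\sigma\subset R_\sigma\ \text{ for all }\sigma .
\end{equation}

So $f$ is pulled back from the manifold of pairs $(R,z)$, over which $D_I(V)$ is a
fiber bundle. Pulling back along a bundle of manifolds does not change the stalks
of $R^if_*A$. We may therefore work on the manifold of triples $(R,w_1,w_2)$,
where $w_1,w_2$ is an oriented basis of $z$.

Fix such a triple $(R^0,w^0_1,w^0_2)$ and put $N^0_\sigma=(R^0_\sigma)^\perp$. In
a nearby triple, $R_\sigma$ is the graph of a linear map
$\phi_\sigma\colon R^0_\sigma\to N^0_\sigma$, and $w_k=u_k+\phi_\tau u_k$ with
$u_k\in R^0_\tau$. Let $B_k$ be a small ball around $w_k^0$, and let $\eps$ be
small. The sets
\[
O(\eps)=\{u_1\in B_1,\ u_2\in B_2,\ \|\phi_\sigma\|<\eps\text{ for all }\sigma\}
\]
form a basis of neighborhoods as $B_1$, $B_2$ and $\eps$ vary. Here $\|\cdot\|$
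is the operator norm. In these coordinates \eqref{incidence} reads
\[
u_1,u_2\in\pi_\tau(U_\tau),\qquad
\phi_\sigma(\pi_\sigma u)=u-\pi_\sigma u\ \text{ for all }u\in\widetilde U_\sigma .
\]

These conditions are affine linear, so they define a convex subset of $O(\eps)$.
A linear map on a subspace of a Euclidean space extends to the whole space with
the same norm. Hence the subset is non-empty if and only if $U$ and
$\widetilde U$ both lie in $\calP(\eps)$. Moreover, every $U\in\calP(\eps)$ lies
between $z$ and $R$ for some point of $O(\eps)$. So it is of type $\tau$, and
$U^\perp$ is isometric to an object of $\calW$.

It follows that $f^{-1}(O(\eps))_\bullet$ has the cohomology of the nerve of a
category equivalent to $\calP(\eps)^{\mathrm{op}}$. By Lemma~\ref{contract} this
nerve is non-empty, and its reduced classes of degree less than $n$ vanish over
$O(\eps/\kappa)$. This proves the theorem. \qed

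\section{Simplicial schemes and the global comparison}\label{global}

Let $\tau'$ be another real place. Let $V'$ be the space with $V'_f\simeq V_f$
such that
\[
q_{\tau'}(V')=s_{\tau'}+2,\qquad q_\sigma(V')=s_\sigma\ \ (\sigma\neq\tau').
\]
It exists by \cite[72:1]{OM}. Indeed, changing a negative index by $2$ preserves
the determinant and changes the sign of the Hasse invariant, and we do this at two
places. We identify $V_f'$ with $V_f$ and write
\[
Z=Z_{(\tau,J)}(V)_K,\qquad Z'=Z_{(\tau',J)}(V')_K .
\]
The category $\calW$, the functor $D_J$ and the integer $n$ are the same for $V$
and $V'$. A prime will denote the analogue for $V'$ of an object attached to $V$.
Fix $\alpha\in\Aut(\C)$ with $\alpha\circ\tau=\tau'$.

\subsection{The diagram of Shimura varieties}
For $W\in\calW$, let $S(W)$ be the set of isomorphism classes of triples
$(U,z,\eta)$, where $U$ is of type $\tau$, $z\in\Omega(U)$, and
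$\eta\colon V_f\to U_f\oplus W_f$ is an isometry. Isomorphisms are given by
isometries of $U$. The group $G(\A_f)$ acts through $\eta$. A morphism
$W_0\to W_1=W_0\oplus P$ induces a map $S(W_1)\to S(W_0)$, which replaces $U$ by
$U\oplus P$.

A triple determines the embedding $e=\eta^{-1}|_{W_f}$ of $W_f$ in $V_f$. The
triples with a given $e$ form the set $M_\tau(\bU_e)$, where
$\bU_e=e(W_f)^\perp$. Hence
\begin{equation}
S(W)_K:=S(W)/K=\coprod_{e\bmod K}M_\tau(\bU_e)/(K\cap\Orth(\bU_e)).
\end{equation}
This is a disjoint union of smooth varieties, and $E$ defines an \'etale local
system on it.

We apply Proposition~\ref{conj} for each $e$. By (a) and (b) we obtain
isomorphisms of schemes
\begin{equation}\label{conjS}
c\colon\alpha S(W)_K\xrightarrow{\ \sim\ }S'(W)_K
\end{equation}
which are natural in $W$ and commute with $G(\A_f)$ as $K$ varies. In particular
they identify the local systems attached to $E$.

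Now consider the simplicial manifold
\begin{equation}
\calB_j=\coprod_{W_0\to\dots\to W_j}S(W_j)_K\times D_J(W_0).
\end{equation}
For a triple in $S(W)$ we have $U\oplus W\simeq V$, by Hasse--Minkowski.
Therefore
\[
\calB_\bullet=G(F)\back\widetilde\calB_\bullet\times G(\A_f)/K .
\]
So there is an augmentation $\calB_\bullet\to Z$ which is isomorphic to $f$
locally on $Z$. Theorem~\ref{acyclic} and the Leray spectral sequence give

\begin{proposition}\label{restriction}
Let $Z^\circ\subset Z$ be open, with inverse image $\calB^\circ_\bullet$. Then
the pullback $H^i(Z^\circ,E)\to H^i(\calB^\circ_\bullet,E)$ is an isomorphism for
$i<n$.
\end{proposition}

\subsection{An algebraic model}
Let $Z^\circ$ be either $Z$ or $Z\smallsetminus C(\xi)$. We remove the
non-algebraic factor $D_J(W_0)$ by passing to its singular simplices. For a chain
$W_0\to\dots\to W_j$ and a singular simplex $\delta\colon\Delta^k\to D_J(W_0)$, put
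\[
S_\delta=\{s\in S(W_j)_K;\ \{s\}\times\delta(\Delta^k)\subset\calB_j^\circ\}.
\]

\begin{lemma}\label{open}
The set $S_\delta$ is Zariski open, and \eqref{conjS} carries it onto
$S'_\delta$.
\end{lemma}

\begin{proof}
There is nothing to prove if $Z^\circ=Z$. Otherwise put $W=W_j$, let
$s=(U,z,\eta)$, and let $y\in\delta(\Delta^k)$. Then $(s,y)$ maps to $C(\xi)$ if
and only if there are $u\in U^t$ and $w\in W^t$ with
\begin{equation}\label{meets}
u\perp z,\qquad w\perp N(y),\qquad \eta^{-1}u+e(w)\in K\xi .
\end{equation}
This depends on $s$ only through $e$ and $L(s)$. Both are preserved by $c$,
according to Proposition~\ref{conj}(c). This gives the second assertion.

For the first, fix $U$ and $\eta$. In \eqref{meets}, the tuples $u$ and $w$ lie in
fixed lattices. Their Gram matrices are totally positive semi-definite and add up
to $(\xi,\xi)$. On $N(y)^\perp$ the form agrees with the majorant attached to $y$,
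and $y$ varies in a compact set. So only finitely many $w$ occur. For each of
them, the Gram matrix of $u$ is fixed. The resulting locus is then a finite union
of special cycles in the given component of $S(W)_K$, and these are Zariski closed
\cite{Ku1}.
\end{proof}

We thus have a bisimplicial scheme over $\C$,
\begin{equation}
\calA^\circ_{j,k}=\coprod_{W_0\to\dots\to W_j}\ \
\coprod_{\delta\colon\Delta^k\to D_J(W_0)}S_\delta .
\end{equation}
The index sets are the same for $V$ and $V'$. So \eqref{conjS} and
Lemma~\ref{open} give an isomorphism of bisimplicial schemes
\begin{equation}\label{conjA}
\alpha\calA^\circ\simeq\calA'^{\,\circ}.
\end{equation}

\begin{lemma}\label{etale}
There is a natural isomorphism
$H^*_{\text{\rm\'et}}(\calA^\circ,E)\simeq H^*(\calB^\circ_\bullet,E)$.
\end{lemma}

\begin{proof}
Artin's comparison theorem \cite[XI.4.4]{SGA} applies to each component of each
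term. So the left side is the singular cohomology of $\calA^\circ(\C)$. This is
the cohomology of a trisimplicial set. Its simplices consist of a chain, a simplex
$\delta$, and a singular simplex $\delta_1$ of $S(W_j)_K$, such that
$\delta_1\times\delta$ has image in $\calB_j^\circ$.

By the Eilenberg--Zilber theorem we may take the diagonal in $(\delta_1,\delta)$.
We obtain those singular simplices of $\calB_j^\circ$ for which the product of the
two projections lies in $\calB_j^\circ$. By compactness, these are exactly the
simplices which lie in an open product set contained in $\calB_j^\circ$. Such
product sets cover $\calB^\circ_j$. The theorem on small simplices, applied for
each $j$, completes the proof.
\end{proof}

\subsection{Moving a negative plane}

\begin{theorem}\label{move}
For $i<n=m-2-\max_\sigma s_\sigma$ there are isomorphisms
\[
\Psi_\alpha\colon H^i(Z_{(\tau,J)}(V)_K,E)\xrightarrow{\ \sim\ }
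H^i(Z_{(\tau',J)}(V')_K,E).
\]
They commute with homomorphisms of coefficients, cup products and Hecke operators.
A class is supported on $C(\xi)$ if and only if its image is supported on
$C'(\xi)$.
\end{theorem}

\begin{proof}
Conjugation by $\alpha$ does not change \'etale cohomology. So
Proposition~\ref{restriction}, Lemma~\ref{etale} and \eqref{conjA} give, for $i<n$,
\begin{equation}\label{chain}
H^i(Z^\circ,E)\simeq H^i_{\text{\'et}}(\calA^\circ,E)\simeq
H^i_{\text{\'et}}(\calA'^{\,\circ},E)\simeq H^i(Z'^{\,\circ},E).
\end{equation}
We define $\Psi_\alpha$ by taking $Z^\circ=Z$, and write $\calA$ for $\calA^\circ$
in this case. Each step is natural in $E$ and multiplicative.

Right translation by $g\in G(\A_f)$ defines finite coverings of $Z$,
$\calB_\bullet$ and $\calA$. The last two are pulled back from the first, and $c$
commutes with them. So each step commutes with pullback and with transfer.

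Finally, the isomorphisms \eqref{chain} for $Z$ and for $Z\smallsetminus C(\xi)$
commute with restriction. Hence $\Psi_\alpha$ identifies the kernels of the two
restriction maps.
\end{proof}

\section{Transfer to a Shimura variety and vanishing}\label{applications}

We return to the notation of the introduction.

\subsection{Proof of Theorem~\ref{main}}
We start with $r$ planes at $\tau_1$. For $j=1,\dots,r-1$, we use
Theorem~\ref{move} to move one plane from $\tau_1$ to $\tau_{j+1}$. At step $j$ we
have $s_{\tau_1}=2r-2j\geq2$, and $s_\sigma\leq2$ at the other places. So
\[
n=m-2-(2r-2j)=p+2j-2\geq p .
\]
We let $\Psi$ be the composite of these isomorphisms. Then (1) and (2) follow from
Theorem~\ref{move} and \ref{cycles}.

For (3), we choose the planes $z_1,\dots,z_r$ one after another. This exhibits
$\pi$ as a tower of bundles whose fibers are complex quadrics of dimensions
$2r-2,2r-4,\dots,0$. On the $j$-th quadric, the Euler class $e_j$ of $z_j$ is the
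hyperplane class up to sign. Each quadric has degree $2$. So integration over the
fiber gives
\[
\pi_*\Bigl(\pi^*\omega\cup\prod_{j=1}^re_j^{\,2r-2j}\Bigr)=2^r\omega .
\]
The classes $e_j$ are invariant under $G(\A_f)$. If $E$ has odd order, we obtain a
left inverse of $\pi^*$ which commutes with Hecke operators. \qed

\subsection{Proof of Theorem~\ref{vanishing}}
The ideal $\mathfrak m$ corresponds to an unramified parameter of the Weil group
$W_{\Q_v}$, with values in the $L$-group of a maximal torus. It is called
\emph{generic} if $H^2(W_{\Q_v},\hat{\mathfrak h}/\hat{\mathfrak t})=0$. Here
$\hat{\mathfrak h}$ and $\hat{\mathfrak t}$ are the Lie algebras of the dual group
and the dual torus over $\Fl$.

We use the main theorem of the preprint \cite{YZ}, which is needed nowhere else in
this paper. Consider a Shimura variety of abelian type, with neat level which is
hyperspecial at an odd prime $v\neq\ell$. Suppose that $\ell$ exceeds the Coxeter
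numbers of the simple factors of the adjoint group. Then the $\Fl$-cohomology,
localized at a generic ideal at $v$, vanishes in degrees less than the complex
dimension.

The space $\Sh_K$ is a finite disjoint union of Shimura varieties for
$\Res_{F/\Q}\SO(V')$, which are of abelian type \cite[2.3.10]{De2}. Their levels
are of the form $\SO(V_f)\cap gKg^{-1}$ with $g\in G(\A_f)$. Conjugation by $g_v$
is an automorphism of $H$ over $\Q_v$, so it preserves hyperspecial subgroups and
genericity. The Coxeter number is at most $m-1$, and the dimension $r(m-2)$ exceeds
$p$. Hence $H^i(\Sh_K,\Fl)_{\mathfrak m}=0$ for $i<p$. Since $\ell$ is odd,
Theorem~\ref{main}(3) gives the result. \qed

\subsection{Two remarks}

\begin{remark}\label{sharp}
Let $p$ be even and $d>r$, so that $Z_K$ and $\Sh_K$ are compact. Then
Theorem~\ref{main} fails in degree $p$.

To see this, consider the complex classes which are fixed by $\Spin(V_f)$ in the
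limit over $K$. By strong approximation they are represented by invariant forms on
each component. So for $K$ sufficiently small, a component of $\Sh_K$ contributes
the cohomology of a product of $r$ quadrics of dimension $m-2$. A component of
$Z_K$ contributes that of $\SO(m)/(\SO(p)\times\SO(2)^r)$. In degree $p$, the first
consists of the polynomials of degree $p/2$ in $e_1,\dots,e_r$. The second has
dimension larger by one, because of the Euler class of $N^\perp$. The numbers of
components agree, by Theorem~\ref{main} for $i=0$. So there is no
Hecke-equivariant isomorphism in degree $p$.
\end{remark}

\begin{remark}
If $d=r$, then $V'$ is indefinite at every real place and has dimension at least
$5$, so it is isotropic. Thus $\Sh_K$ is not compact, while $X_K$ is. Through
$\Psi\circ\pi^*$, a class of degree less than $p$ on the compact manifold $X_K$
acquires restrictions to Borel--Serre faces. The questions studied in \cite{FM2}
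can therefore be asked about the special classes of these compact manifolds too.
\end{remark}

\end{document}
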